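# Analytic destruction of invariant circles for every non-Brjuno rotation number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega$ be an irrational number that violates the Brjuno condition. We prove that every real-analytic twist map can be perturbed, by a trigonometric polynomial potential that is arbitrarily small on an arbitrarily wide complex strip, so that it has no invariant circle of rotation number $\omega$. The map need not be close to integrable, and no regularity of the circle is assumed. Together with KAM theory, this shows that the Brjuno condition is exactly the condition under which an invariant circle can be stable under analytic perturbations.

## 1. Introduction

Let $S:\mathbb R^2\to\mathbb R$ be real-analytic, with $S(x+1,x'+1)=S(x,x')$ and $\sup\partial_1\partial_2S<0$. For a 1-periodic potential $V$, the function $S_V(x,x')=S(x,x')+V(x)$ generates an exact area-preserving twist map of the cylinder. Its orbits correspond to the solutions of
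$$\partial_2S(x_{j-1},x_j)+\partial_1S(x_j,x_{j+1})+V'(x_j)=0.\tag{1}$$

Fix an irrational $\omega$. By Birkhoff's theorem (see [H]), homotopically nontrivial invariant circles are graphs. Such a circle of rotation number $\omega$ is therefore the same thing as a lift $f:\mathbb R\to\mathbb R$ of a circle homeomorphism, with rotation number $\omega$, such that
$$\partial_2S(f^{-1}x,x)+\partial_1S(x,fx)+V'(x)=0.\tag{2}$$
If such an $f$ exists, we say that $V$ *has a circle*. The orbits of $f$ form a minimal foliation in the sense of [MR].

Let $p_n/q_n$ be the convergents of $\omega$ and put $b_n=(\log q_{n+1})/q_n$. The number $\omega$ is *Brjuno* if $\sum b_n<\infty$.

**Theorem.** *Suppose that $\omega$ is not Brjuno. For every $S$ as above and all $\sigma,\varepsilon>0$, there is a real trigonometric polynomial $V$ with $\sup_{|\operatorname{Im}x|\le\sigma}|V|<\varepsilon$ that has no circle.*

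Let $\mathcal E$ be the space of real entire 1-periodic functions, with the topology of uniform convergence on horizontal strips.

**Corollary.** *For irrational $\omega$, the following are equivalent.*

1. *$\omega$ is not Brjuno.*
2. *For every $S$, the potentials without a circle form an open dense subset of $\mathcal E$.*
3. *For $S=\frac12(x'-x)^2$, the potentials without a circle accumulate at $0$ in $\mathcal E$.*

*Proof.* Assume 1. Density follows by applying the theorem to each $S_V$. The maps $f$ are bi-Lipschitz, locally uniformly in $V$ (§2), so having a circle is a closed condition. This gives 2, which implies 3. Finally, 3 implies 1 by the KAM theorem: a Brjuno circle of an integrable twist map persists under all sufficiently small analytic perturbations ([G], [BF, Theorem F]). ∎

### Previous results

Mather [M] proved that circles with Liouville rotation number can be destroyed by $C^\infty$-small perturbations. Mramor and Rink [MR] extended this to recurrence relations of finite range. They conjectured that every minimal foliation can be destroyed by small holomorphic perturbations if and only if its rotation number is not Brjuno.

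To my knowledge, the best analytic destruction results are those of Forni [F]. He treats integrable maps when $\limsup b_n>0$, and general analytic twist maps under a stronger arithmetic condition. Bessi [Be] has a similar result for integrable Hamiltonian flows. For every non-Brjuno $\omega$, Bounemoura [Bo] used Yoccoz's circle diffeomorphisms [Y] to destroy the *analytic conjugacy* to a rotation by perturbing an integrable map. In his examples the invariant circle itself survives.

The theorem proves the conjecture of [MR] for all twist maps, that is, for nearest-neighbour interactions. When $b_n\to0$ it is new even for the integrable map. Interactions of longer range are not treated here.

### Idea of the proof

When $b_n\to0$, the effects of many resonances must be accumulated. We assume that the circle survives all small perturbations, and bound $\sum b_n$.

In §2 we show that if the invariant measure has density about $1/L$ on some interval, then $b_n\lesssim1/L$ at all much later scales. If there is no such interval, the circle is well approximated by a univalent function on a complex strip (§4). In §3 we carry such approximations from one scale to the next. The strip may shrink, but its image keeps almost the same height.

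This gives a lower bound for the resonant term that a small potential can create. In §5 we use complex parameters and the three-lines theorem to show that a positive quantity $\psi$, initially of order $1/L$, drops by about $b_n/\pi$ at each strong resonance. The drop continues until a new interval of very low density appears. Summing over these episodes gives $\sum b_n<\infty$.

Several ideas are borrowed. Lemma 2 uses the two-step perturbation of Mather and Forni. Lemma 3 is in the spirit of the effective closing lemma of [AFLXZ]. Section 3 uses the Newton scheme of Levi and Moser [LM] and Neishtadt's averaging [N]. The picture of a height lost at each scale, and the use of subharmonicity in a parameter, come from one-dimensional dynamics [Y], [BC].

### Standing assumptions

Fix $\sigma\ge1$ and $0<\varepsilon\le1/4$, and write $\|V\|=\sup_{|\operatorname{Im}x|\le\sigma}|V|$. We assume, for a contradiction, that

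> $\sum b_n=\infty$, and every real trigonometric polynomial with $\|V\|<2\varepsilon$ has a circle.

A real trigonometric polynomial with $\|V\|\le\varepsilon$ is called *admissible*. Positive constants $c,C$ depend only on $S,\omega,\sigma,\varepsilon$.

We only use indices $n\ge2$. Recall that $q_{n+2}\ge2q_n$, that $\frac1{2q_{n+1}}<|q_n\omega-p_n|<\frac1{q_{n+1}}$, and that $\operatorname{dist}(k\omega,\mathbb Z)\ge|q_n\omega-p_n|$ for $0<|k|<q_{n+1}$.

Call $n$ *critical* if $b_n\ge(\log q_n)^{-5}$. The other $b_n$ have a finite sum. List the critical indices as $n_1<n_2<\cdots$ and put $Q_i=q_{n_i}$. Then $\sum b_{n_i}=\infty$, and for large $i$,
$$Q_{i+1}\ge q_{n_i+1}\ge\exp(Q_i^{0.9}).\tag{3}$$

## 2. Real estimates

Let $f$ be a circle for $V$, with $\|V\|\le1$. Then $|f^jx-x-j\omega|<1$. Subtracting (2) at two points $x<\tilde x$ gives
$$(f\tilde x-fx)+(f^{-1}\tilde x-f^{-1}x)\le C(\tilde x-x),$$
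so $f$ is uniformly bi-Lipschitz.

Let $u'(x)=\partial_2S(f^{-1}x,x)$. Differentiation and (2) show that $S_V(x,x')=R(x,x')+u(x')-u(x)+\text{const}$, where
$$R(x,x')=\int_{fx}^{x'}\big(\partial_2S(x,z)-\partial_2S(f^{-1}z,z)\big)\,dz.$$
By the twist condition,
$$R\ge c\,(x'-fx)^2,\qquad\text{and}\qquad R\le C(x'-fx)^2\ \text{ if }|x'-fx|\le2.\tag{4}$$

Let $g$ be the Poincaré semiconjugacy. It is continuous and nondecreasing, with $g(x+1)=g(x)+1$ and $g\circ f=g+\omega$. Put $\mu=dg$. By (1), (2) and the twist condition, $x_{j+1}-fx_j$ has the same sign as $x_j-fx_{j-1}$. Hence
$$g(x_j)-j\omega\ \text{ is monotone in }j\text{ along every solution of (1).}\tag{5}$$
This last fact needs no bound on $V$.

We fix one circle for each potential that has one, and define
$$L_n(V)=q_n\max\{|I|:\ I\text{ an interval},\ \mu(I)\le1/q_n\}\ \ge1.$$
Every interval satisfies $|I|\le L_n(V)\,(\mu(I)+1/q_n)$.

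**Lemma 1.** *Let $V$ be admissible, and let $\tilde V$ be a real $C^2$ potential that has a circle. If $\sup_{\mathbb R}|V'-\tilde V'|\le e^{-C_0q_{n+2}}$, with $C_0$ a large constant, then $L_n(\tilde V)\ge c_0L_n(V)$.*

*Proof.* Let $x_j=f^j(0)$ for $0\le j\le q_{n+1}$. Orbits of $f$ are ordered like orbits of the rotation. So the first $2q_{n+2}$ iterates of any arc between two of these points cover the circle. The points are therefore $e^{-Cq_{n+2}}$-separated mod 1.

Let $\tilde x$ solve (1) for $\tilde V$, with the same first two terms. Errors grow at most like $C^j$, so $|\tilde x_j-x_j|$ is less than a tenth of this separation. Thus $\tilde x_{q_m}-\tilde x_0-p_m$ has the sign of $q_m\omega-p_m$ for $m=n,n+1$. These two signs are opposite, so (5) gives
$$|\tilde g(\tilde x_j)-\tilde g(\tilde x_0)-j\omega|\le1/q_n\qquad(0\le j\le q_n).$$
Every gap of $\{\tilde x_j\}_{j<q_n}+\mathbb Z$ therefore has $\tilde\mu$-mass at most $5/q_n$.

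On the other hand, an interval of $\mu$-mass at most $1/q_n$ contains at most three points of $\{x_j\}_{j<q_n}+\mathbb Z$. So this set has a gap of length at least $L_n(V)/(4q_n)$. The corresponding gap for $\tilde x$ is at least half as long. ∎

**Lemma 2.** *If $V$ is admissible and $m\ge n$, then*
$$\log q_{m+1}\le C\big(q_m/L_n(V)+q_{n+2}+\log q_m\big).$$
*In particular, $\log q_{m+1}\le Cq_m$ for all $m$.*

*Proof.* Write $p,q,q'$ for $p_m,q_m,q_{m+1}$. We may assume $q'\ge100q$. We treat the case $q\omega>p$; the other is symmetric. Put
$$t=c_0L_n(V)/(4q),\qquad d=\lceil4/t\rceil,\qquad \rho=\exp\big(-C_1(d+q_{n+2}+\log q)\big),$$
with $C_1$ large.

*Step 1: a nondegenerate minimizer.* For sequences with $x_{j+q}=x_j+p$, let $\mathcal A_V(x)=\sum_{j=0}^{q-1}S_V(x_j,x_{j+1})$. Let $M(x)\in\mathbb R^{2d}$ have the components $\sum_{j<q}\cos2\pi kx_j$ and $\sum_{j<q}\sin2\pi kx_j$, for $1\le k\le d$.

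Let $x^-$ minimize $\mathcal A_V-\rho|M|^2$. Let $W$ be the trigonometric polynomial with coefficient vector $-2\rho M(x^-)$, and put $V_1=V+W$. Expanding the square gives
$$\mathcal A_{V_1}(x)-\mathcal A_{V_1}(x^-)\ge\rho\,|M(x)-M(x^-)|^2.\tag{6}$$
For large $C_1$ we have $\|W\|<\varepsilon/2$, and Lemma 1 gives $L_n(V_1)\ge c_0L_n(V)$.

Now let $f,g,\mu$ belong to $V_1$. By (5), $g(x^-_j)-g(x_0^-)$ is within $2/q'$ of $jp/q$. So $x^-$ is ordered like an orbit of the rotation by $p/q$, and each gap of $\{x_j^-\}+\mathbb Z$ has mass at least $1/(2q)$. An interval of mass at most $1/q_n$ meets at most $4q/q_n$ gaps. Hence some gap has length at least $t$. After relabelling, this gap is $I=(x_0^-,x_0^+)$, where $x^+$ is the next translate of $x^-$.

*Step 2: the displacement in $I$.* Put $F=f^q-p$, so that $F>\mathrm{id}$. We claim that
$$F\xi-\xi\ge\lambda\operatorname{dist}(\xi,\partial I)\quad\text{for }\xi\in I,\qquad\text{where }\lambda=ct\sqrt\rho.\tag{7}$$

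Extend $(f^j\xi)_{0\le j<q}$ periodically to a sequence $x$, and let $\tilde x=\min(\max(x,x^-),x^+)$. The twist condition gives $\mathcal A(x\vee z)+\mathcal A(x\wedge z)\le\mathcal A(x)+\mathcal A(z)$. Since $x^\pm$ are minimizers, $\mathcal A_{V_1}(\tilde x)\le\mathcal A_{V_1}(x)$. By (4) and (6),
$$\rho\,|M(\tilde x)-M(x^\pm)|^2\le C(F\xi-\xi)^2.$$

Suppose that $\xi$ lies in the left half of $I$, and let $J$ be the right half. Selberg's minorant [Mo, Ch. 1] is a trigonometric polynomial $P\le1_{J+\mathbb Z}$ of degree at most $d$ with $\int_0^1P=|J|-\frac1{d+1}\ge t/4$. Let $w$ be the mean-zero primitive of $\int_0^1P-P$. Its coefficient vector is bounded, and $w'\ge t/4$ outside $J+\mathbb Z$. Therefore
$$C|M(\tilde x)-M(x^-)|\ge\sum_{j<q}\big(w(\tilde x_j)-w(x_j^-)\big)\ge\tfrac t4(\xi-x_0^-).$$
The right half is treated in the same way, using $x^+$. This proves (7).

*Step 3: almost heteroclinic orbits.* Put $u=\lambda t/4$. It suffices to prove $q'<(q/u)^{20}$, so suppose the contrary.

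Let $\xi_1$ be the midpoint of $I$. Since $\mu(I)\ge1/(2q)$, the $F$-orbit of $\xi_1$ stays in $I$ for $\lfloor q'/(5q)\rfloor$ steps in one time direction. By (7), two consecutive points of this orbit are within $\eta=Ce^{-\lambda q'/(10q)}$ of one endpoint of $I$. At that endpoint, $F-\mathrm{id}\le C^q\eta$.

By (4) and minimality, $|x^\pm_{j+1}-fx_j^\pm|\le C^q\eta$ for all $j$. Hence $|f^jx_0^\pm-x_j^\pm|\le C^{q+|j|}\eta$.

Let $k=\lceil(q/u)^{10}\rceil$ and $T=kq<q'$. Then $C^{q+T}\eta\le e^{-\lambda k}$. Together with (7), this gives
$$|f^{\pm T}\xi-x^\pm_{\pm T}|\le Ce^{-\lambda k/2}$$
for all $\xi$ in the middle half of $I$. Replace the endpoints of $(f^j\xi)_{|j|\le T}$ by $x^-_{-T}$ and $x^+_T$. By (4), the resulting segment minimizes the action among segments with these endpoints, up to an error $Ce^{-\lambda k}$.

*Step 4: a second perturbation.* Let $\xi_2=\xi_1+u$ and $D=\lceil(q/u)^3\rceil$. Define
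$$W_2(x)=\kappa\cos^{2D}\!\big(\pi(x-\xi_2)\big)\prod_{j<q}\sin^2\!\big(\pi(x-x_j^-)\big),\qquad\kappa=\tfrac\varepsilon2e^{-2\pi\sigma(D+q)}.$$
The potential $V_2=V_1+W_2$ has a circle. It also satisfies (6), because $W_2\ge0$ vanishes on $x^-$. So Steps 2 and 3 apply to it.

Let $z^1$ be the segment of Step 3 for $(V_1,\xi_1)$, and $z^2$ the one for $(V_2,\xi_2)$. Adding their two almost-minimality inequalities gives
$$W_2(\xi_2)\le\sum_jW_2(z_j^2)\le\sum_jW_2(z_j^1)+Ce^{-\lambda k}.$$
Since $T<q'$, the segment $z^1$ avoids $(\xi_1,\xi_1+2u)\subset I\cap(\xi_1,F\xi_1)$ mod 1. Hence
$$\sum_jW_2(z_j^1)\le2T\kappa e^{-Du^2}\le\tfrac12\kappa(t/2)^{2q}\le\tfrac12W_2(\xi_2).$$
It follows that $e^{-CD}\le W_2(\xi_2)\le Ce^{-\lambda k}$. This is false, because $\lambda k\ge(q/u)^9$ and $u$ is small. ∎

We next bound the distortion of $f$. The linearization of (1) along an orbit of $f$ is a Jacobi operator with off-diagonal entries $-a_j$, where $a_j=-\partial_1\partial_2S(x_j,x_{j+1})\in[c,C]$. Suppose it has a positive solution $\psi_j$ on $[0,T]$ with $\psi_{j+1}/\psi_j\in[c,C]$. Put $c_i=\sum_{0\le l<i}(a_l\psi_l\psi_{l+1})^{-1}$. The Dirichlet Green function is symmetric, and for $i\le j$,
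$$0\le G(i,j)=\psi_i\psi_j\frac{c_i(c_T-c_j)}{c_T}\le C\frac{\psi_j}{\psi_i}\sum_{l\le i}\Big(\frac{\psi_i}{\psi_l}\Big)^2.\tag{8}$$

**Lemma 3.** *Let $V$ be admissible and $i$ large, and suppose $L_{n_i+1}(V)\le i^2$. Then $\log\operatorname{Lip}(f^j)\le C(0.95)^{i/5}Q_i$ for $|j|\le Q_i$.*

*Proof.* Let $\lambda(k)=k^{-1}\max\big(1,\max_{|j|\le k}\log\operatorname{Lip}f^j\big)$. We show that, for a large constant $C_2$,
$$\lambda(K)\le0.95\,\lambda(k)\qquad\text{if }k\ge i^2\text{ and }K=\lceil e^{C_2k}\rceil\le Q_i.\tag{9}$$
By (3), this can be iterated $\lfloor i/5\rfloor$ times starting from $k=i^2$. The lemma then follows by subadditivity.

Put $\lambda=\lambda(k)$ and $\Gamma=e^{\lambda k}$, so that $\operatorname{Lip}f^j\le\Gamma e^{\lambda|j|}$ for all $j$. Suppose (9) fails. After possibly reversing time, there is a point $x$ at which all $\psi_j=(f^j)'(x)$ exist, and $\psi_{K'}\le e^{-0.95\lambda K}$ for some $0<K'\le K$.

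Choose a subinterval of $[0,K']$ over which $\log\psi_j+0.9\lambda j$ drops the most. The drop is at least $0.05\lambda K$, so the length $T$ of this subinterval is at least $K/3$. Relabel it $[0,T]$. By maximality,
$$\Gamma^{-1}e^{-\lambda j}\le\frac{\psi_j}{\psi_0}\le e^{-0.9\lambda j},\qquad e^{0.9\lambda(T-j)}\le\frac{\psi_j}{\psi_T}\le\Gamma e^{\lambda(T-j)}.$$
Put $m_j=\min(j,T-j)$. For $l\le j$ these bounds give $\psi_j/\psi_l\le\Gamma e^{-0.9\lambda(j-l)+0.1\lambda\min(m_l,m_j)}$. By (8),
$$G(j,l)\le C\Gamma^3\lambda^{-1}e^{-0.6\lambda|j-l|+0.3\lambda\min(m_j,m_l)}.$$

For $x'>x$, the differences $d_j=f^jx'-f^jx$ solve the Jacobi equation with forcing $O(d_j^2)$. In the norm $|d|_*=\max_je^{\lambda m_j/2}d_j$, the Green function bound gives
$$|d|_*\le\Omega\big(\max(d_0,d_T)+|d|_*^2\big),\qquad\Omega=C\Gamma^3\lambda^{-2}\le e^{Ck}.$$
Increase $x'$ from $x$ until $\max(d_0,d_T)=r:=1/(8\Omega^2)$. By continuity, $|d|_*\le2\Omega r$. Say $d_0=r$; the other case is symmetric.

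There is $j_0\le Ck^2$ such that $d_j\le r/4$ for $j_0\le j\le T/2$. By Dirichlet's theorem, some positive multiple $j\le100kj_0/r$ of $j_0$ satisfies $|j\omega-p|\le r/(100k)$ with $p\in\mathbb Z$. For large $C_2$ we have $j\le T/2$. Since $L_{n_i+1}(V)\le k$,
$$|f^j-\mathrm{id}-p|\le k\big(|j\omega-p|+1/K\big)\le r/10.$$
Thus $d_j\ge4r/5$, a contradiction. ∎

## 3. Univalent approximate solutions

A *strip* is a set $\Sigma=\{-y_-<\operatorname{Im}\theta<y_+\}$ with $y_\pm>0$. We write $\mathbb S_y=\{|\operatorname{Im}\theta|<y\}$. The *depth* of a point of $\Sigma$ is its distance to $\partial\Sigma$.

Let $X$ be univalent on $\Sigma$, with $X(\theta+1)=X(\theta)+1$. Put
$$w(X)=\min y_\pm,\qquad\ell_\pm(X)=\sup(\pm\operatorname{Im}X),\qquad m(X)=\sup|X'|,$$
$$M_X(y)=\sup_{\mathbb S_y}|\operatorname{Im}X|,\qquad h_X(t)=\sup\{y\le w(X):M_X(y)\le t\}.$$
The function $M_X$ is convex and nondecreasing. Also $M_X(y)\ge y$, because $X-\mathrm{id}$ has the same mean on all horizontal lines. By univalence, the images of these lines are ordered like the lines themselves. So $\ell_+$ is approached at the upper edge of $\Sigma$, and $\ell_-$ at the lower edge.

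Choose $\sigma_0\le1/4$ so that $S$ is holomorphic and bounded on
$$\{|\operatorname{Im}x|,|\operatorname{Im}x'|<2\sigma_0,\ |x'-x-\omega|<3\},$$
with $|\partial_1\partial_2S|\ge c$ and $|\arg(-\partial_1\partial_2S)|\le1/10$ there. Write $X^\pm(\theta)=X(\theta\pm\omega)$ and
$$E(X)=\partial_2S(X^-,X)+\partial_1S(X,X^+)+V'(X),\qquad a=-\partial_1\partial_2S(X,X^+)\,X'\,(X')^+.$$
The function $X'E(X)$ has mean zero, since its mean equals that of $\frac d{d\theta}S_V(X,X^+)$.

We fix a large integer $B$, then a much larger integer $A$. In this section, $q$ and $N\ge q$ are large in terms of both. **Exponents $C$ in bounds $N^C$ never depend on $A$ or $B$.** We write $O(N^{-\infty})$ for quantities smaller than every power of $N$.

**Definition.** A possibly complex pair $(V,X)$, with $X$ as above, is an *$N$-solution* if:

* $w(X)\ge N^{-1/2}$, $\ell_\pm(X)\le\sigma_0$, $m(X)\le N$, and $|X^+-X-\omega|\le2$ on $\Sigma$;
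* $|X'|\ge1/N$ and $|\arg X'|\le1/10$ on $\mathbb R$;
* $V$ is holomorphic and $|V|\le1$ on $\{|\operatorname{Im}x|<\max\ell_\pm+N^{-2}\}$;
* $|E(X)|\le2N^{-B}$ on $\Sigma$.

It is *real* if $V$ and $X$ are real on $\mathbb R$ and $\Sigma$ is symmetric.

By Koebe's distortion theorem, $|X'|^{\pm1}$ and $|a|^{\pm1}$ are at most $N^C$ at depth at least $N^{-2}$. On $\mathbb R$ we have $|\arg a|\le3/10$, so $|\int_0^11/a|\ge N^{-C}$.

Fix an index $n$, and write $p,q,q'$ for $p_n,q_n,q_{n+1}$. Put
$$\alpha=\omega-p/q,\qquad\beta=b_n/\pi,\qquad\delta=(\log N)^2/q.$$
By Lemma 2, $\log q'\le Cq$. Let $[F]$ denote the average of the translates of $F$ by multiples of $1/q$, and let $\hat F(k)$ denote Fourier coefficients.

A function bounded by $N^C$ with no modes $|k|<q$ is $O(N^Ce^{-2\pi qd})$ at depth $d\ge1/N$. In particular it is $O(N^{-\infty})$ at depth $\delta/20$.

The step is *resonant* if $q'\ge N^A$. In that case, let $e$ be the mean-zero primitive of $X'E(X)$, where $E$ is computed with the shift $p/q$ in place of $\omega$. In a resonant step, $a$ is also computed with this shift.

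Call an $N$-solution *wide* if $w(X)\ge q^{-1/10}$ and $\log N\le q^{1/10}$.

**Proposition 4.** *Let $(V,X)$ be a wide $N$-solution. Put $N'=q'$ if the step is resonant, and $N'=Nq'/q$ otherwise. There is a $1/q$-periodic function $Z$ of mean zero, with $Z=0$ in the nonresonant case, such that the number*
$$Y=\inf_{k\ne0}\frac{-\log|\hat Z(k)|}{2\pi|k|}$$
*has the following properties.*

**(a)** *$Y\ge w(X)-\beta-\delta$. In the resonant case there is $\bar T$, with $N^{-C}\le|\bar T|\le N^C$, such that*
$$\hat Z(\pm q)=\bar T\alpha^{-2}\Big(\hat e(\pm q)+O\big(N^{C-6B/5}e^{-2\pi qw(X)}\big)\Big).$$

**(b)** *If $Y\ge4\delta$, there is a univalent map $\chi$ from a strip into $\Sigma$, commuting with $\theta\mapsto\theta+1$, such that $\tilde X=X\circ\chi$ satisfies:*

1. *$|E(\tilde X)|\le(N')^{-B}$, and $\sup|\tilde X^+-\tilde X-\omega|\le\sup|X^+-X-\omega|+N^{-10}$;*
2. *$m(\tilde X)\le q'(\log q')^{-100}$ in the resonant case, and $m(\tilde X)\le(1+N^{-10})m(X)$ otherwise;*
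3. *$\ell_\pm(\tilde X)\ge\ell_\pm(X)-3\delta\,m(X)$;*
4. *$|w(\tilde X)-y^*|\le\delta$ and $|\chi-\mathrm{id}|\le N^{-20}$ on $\mathbb S_{y^*-\delta}$, where $y^*=\min(Y,w(X))$.*

**(c)** *Suppose that $Y<4\delta$, the pair is real, and $V$ is admissible. Then either $L_{n+1}(V)\ge c\log q$, or $Y\ge-\delta$ and there is a real univalent $\tilde X=X\circ\chi$ satisfying 1–3 and*
$$\tilde X'\ge1/q'\text{ on }\mathbb R,\qquad q^{-2}\le w(\tilde X)\le5\delta,\qquad\chi(\mathbb S_{q^{-2}})\subset\mathbb S_{1/q}.$$

**(d)** *Near $\mathbb R$, the function $Z$ and the function $\tilde X$ of (b) do not depend on the choice of $\Sigma$. They depend holomorphically on parameters if $(V,X)$ does, and they are real for real data.*

In case (b), property 4 shows that $|\tilde X-X|$ and $|\log(\tilde X'/X')|$ are at most $N^{-10}$ on $\mathbb R$. It also gives
$$\big|h_{\tilde X}(t)-\min(h_X(t),Y)\big|\le3\delta\qquad\text{whenever }h_X(t)\ge4\delta.\tag{10}$$

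To start the induction we need a version for thin strips.

**Proposition 5.** *Let $(V,X)$ be a real $N$-solution with $V$ admissible. Suppose that $q'\ge N^A$ and $N^{-1/2}\le|[1/a]|\le N^{1/2}$ on $\Sigma$. Put $N'=\exp(N^5)$. Then either $L_{n+1}(V)\ge c\log q$, or there is a real $N'$-solution $(V,\tilde X)$ that satisfies property 1 and has $w(\tilde X)\ge N^{-5}$.*

We prove the two propositions together, referring to the *wide* and the *thin* case.

### The nonresonant step

Differentiating $E$ gives
$$X'\,DE(X)(X'v)=X'v\,E(X)'-a(v^+-v)+a^-(v-v^-).$$
Let $\Pi_q$ be the projection onto the modes $|k|<q$. For the nonzero ones, $\operatorname{dist}(k\omega,\mathbb Z)\ge1/(2q)$. Solve $F-F^-=\Pi_q(X'E)$, choosing the free constant so that $\int_0^1F/a=0$. Then solve $v^+-v=\Pi_q(F/a)$ with $\int_0^1v=0$.

Suppose $|E(X)|\le\eta\le2N^{-B}$. At depth $d=C(\log N)/q$, with $C$ large, we get $|v|,|v'|\le N^C\eta$ and
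$$|E(X\circ(\mathrm{id}+v))|\le N^C(\eta^2+\eta e^{-qd})\le\eta/N.$$
Repeat this $B(A+1)$ times. Since $N'\le N^{A+1}$, the error becomes at most $(N')^{-B}$. The total loss of width is less than $\delta$, and the composed change of variable $\chi$ is $N^{C-B}$-close to the identity in $C^1$. Restricting $\chi$ to depth $\delta$ proves (b).

### The resonant step

**Step 1: averaging.** With the shift $p/q$ we have $|E|\le3N^{-B}$, so $|e|\le N^{C-B}$. Let $u'(\theta)=\partial_2S(X(\theta-p/q),X(\theta))X'(\theta)$. In the variable $\theta$, equation (1) has the generating function
$$S_V(X(\theta),X(\theta'))-u(\theta')+u(\theta)=\text{const}+e(\theta)+\tfrac12a(\theta)z^2+O(N^Cz^3),$$
where $z=\theta'-\theta-p/q$ and $|z|\le N^{-C}$. Indeed, at $z=0$ the $\theta'$-derivative vanishes, the $\theta$-derivative is $X'E$, and the mixed derivative is $-a$.

The Legendre transform in $z$ is $K(\theta,I)=I^2/(2a)-e+O(N^CI^3)$, up to a constant. The twist map becomes the map $G$ given by
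$$\theta'=\theta+p/q+\partial_IK(\theta,I'),\qquad I=I'+\partial_\theta K(\theta,I').$$

Put $r=N^{-2B/5}$ and $I=rJ$. We work on $|J|<3$, at depth at least $1/N$. Let $\mathcal R$ be the translation of $\theta$ by $p/q$. Replacing $K$ by $tK$ shows that $\mathcal R^{-1}G$ is the time-one map of a Hamiltonian
$$h(t,\theta,J)=r\big(J^2/(2a)-e/r^2+O(N^Cr)\big),\qquad0\le t<1.$$
Extend it by $h(t+1,\cdot)=h(t,\cdot)\circ\mathcal R$. It is then $q$-periodic in $t$.

Suppose $h=h_0+h_1$ with $h_0$ autonomous; initially $h_0=0$. Let $\bar h_1$ be the time average of $h_1$. Let $k$ be the time primitive of $h_1-\bar h_1$ with zero time average. For each $t$, change variables by the time-one map of $k(t,\cdot)$. This preserves the symmetry of $h$, so it conjugates $G$ to a map of the same form.

The new Hamiltonian is $(h_0+\bar h_1)+h_2$. After shrinking the domain by $N^{-8}$, Cauchy's estimates give
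$$|h_2|\le CN^{16}|k|\,(|h_0|+|h_1|)\le N^Cr|h_1|\le|h_1|/10$$
in supremum norms. After $\lceil N^6\rceil$ such steps, $G$ is conjugate, up to an error $O(e^{-N^6})$, to $\mathcal R$ composed with the time-one map of an autonomous Hamiltonian
$$H=r\big([1/a]J^2/2-[e]/r^2+O(N^Cr)\big).$$
This Hamiltonian is $1/q$-periodic in $\theta$.

**Step 2: pendulum coordinates.** Let $\Sigma_0$ be $\Sigma$ shrunk by $C(\log N)/q$ in the wide case, and by $3/N$ in the thin case. Near $\overline{\Sigma_0}$ we have $|[1/a]|\ge N^{-C}$. In the wide case, $[1/a]$ is even within one percent of its mean there.

Thus $H(\theta,\cdot)$ has a nondegenerate critical point $J_*(\theta)=O(N^Cr)$. Let $v=J+O(N^Cr)$ be the Morse coordinate, normalized by $\partial_Jv=1$ at $J_*$. Up to a constant,
$$H=r\mathcal H,\qquad\mathcal H=\tfrac12T(\theta)v^2-U(\theta),\qquad d\theta\wedge dJ=(1+v\rho(\theta,v))\,d\theta\wedge dv.$$
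Here $T,U,\rho$ are $1/q$-periodic in $\theta$, the function $U$ has mean zero, and
$$T=[1/a]+O(N^Cr),\qquad U=[e]/r^2+O(N^Cr),\qquad\rho=O(N^Cr).$$
The flow $\mathcal F^t$ of $H$ preserves $\mathcal H$ and satisfies $\dot\theta=rTv/(1+v\rho)$. Altogether, on $\Sigma_0\times\{|v|<1\}$,
$$G\circ\Phi=\Phi\circ\mathcal R\circ\mathcal F^1+O(e^{-N^6}),\qquad\Phi=\mathrm{id}+O(N^Cr).\tag{11}$$
These estimates hold on a $1/N$-neighbourhood, so they also hold for derivatives, up to factors $N^C$.

Put $\bar T=\int_0^1T$, $\nu_0=\alpha/r$, and
$$Z=\bar TU/\nu_0^2.$$
Then $1/q'\le|\nu_0|\le N^B/q'$. On $\Sigma_0$ we have $|U|\le N^{C-B/5}$ and $|Z|\le q'^2$. Cauchy's estimates for Fourier coefficients now give (a).

In (c) and in the thin case, let $\Lambda^2$ be the oscillation of $Z$ on $\mathbb R$, and let $K_0=\max_{\mathbb R}T/\min_{\mathbb R}T$. Then $K_0\le2$ in (c), and $K_0\le2N$ in the thin case. Until Step 6 we assume
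$$\Lambda\le\log q\ \text{ in (c)},\qquad\Lambda\le N^2\ \text{ in the thin case}.\tag{12}$$

**Step 3: the level curve.** Over $\mathbb R$, consider the level curves $Tv=\nu_0\sqrt{2(T/\bar T)(c_*+Z)}$ of $\mathcal H$. We choose the constant $c_*$ so that the flow has mean speed $\alpha$:
$$\int_0^1\big(2(T/\bar T)(c_*+Z)\big)^{-1/2}d\theta+\nu_0\int_0^1\frac{\rho(\theta,v(\theta))}{T}\,d\theta=1.\tag{13}$$

In (b), both $Z$ and $T/\bar T-1$ are $O(N^{-\infty})$ on $\mathbb S_{y^*-\delta/10}$. So (13) has a unique solution near $1/2$.

In the two real cases, the left side tends to infinity as $c_*\downarrow-\min Z$. It is less than 1 at $c_*=2K_0-\min Z$. We take a solution between these values.

Define $\nu$ by $1/\nu=\int_0^1d\theta/(Tv)$. Then $\nu_0/\nu=1+O(\nu_0)$. The function
$$P=2(\nu_0/\nu)^2(T/\bar T)(c_*+Z)$$
is holomorphic near $\overline{\Sigma_0}$ and bounded there by $q'^3$. Let $\varphi$ solve $\varphi'=\sqrt{P(\varphi)}$ with $\varphi(0)=0$. Since $\int_0^1P^{-1/2}=1$,
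$$\varphi''=\tfrac12P'(\varphi),\qquad\varphi(u+1/q)=\varphi(u)+1/q.$$
In (b), $\varphi=\mathrm{id}+O(N^{-\infty})$ on $\mathbb S_{y^*-\delta/5}$.

In the real cases, $P_0:=\max_{\mathbb R}P$ satisfies $1\le P_0\le3K_0(2K_0+\Lambda^2)$. By the three-lines theorem, $|P|\le2P_0$ on $\mathbb S_\eta$, where $\eta=c\,w(X)/\log q'$. So $\varphi$ extends to $\mathbb S_{c\eta/\sqrt{P_0}}$, with $|\varphi'|\le\sqrt{2P_0}$ there. Since $P>0$ on $\mathbb R$, we have $P'^2\le2P\sup_{\mathbb R}|P''|$. Hence, on $\mathbb R$,
$$|\varphi''/\varphi'|\le C\sqrt{P_0}/\eta,\qquad\varphi'\ge\exp\big(-C\sqrt{P_0}/(q\eta)\big).\tag{14}$$
In (c), this gives $\varphi'\ge q'^{-1/10}$ on $\mathbb R$ and $|\varphi'|\le C\log q$ on $\mathbb S_{2q^{-2}}$. In the thin case, $\varphi'\ge\exp(-CN^4)$ on $\mathbb R$, and $\varphi$ extends to $\mathbb S_{cN^{-4}}$.

**Step 4: univalent continuation.** Let $\Sigma_*$ be the maximal strip to which $\varphi$ extends with values in $\Sigma_0$. It has finite width, because $\varphi-\mathrm{id}$ has the same mean on all horizontal lines.

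*The function $\varphi$ is univalent on $\Sigma_*$.* Suppose $\varphi(u_1)=\varphi(u_2)$ with $u_1\ne u_2$. Then $\varphi'(u_1)=\pm\varphi'(u_2)$, and we use uniqueness for the second-order equation.

* With the minus sign, $\varphi(u_1+u_2-u)=\varphi(u)$ on the horizontal line through $u_1$. This contradicts $\varphi(u+1)=\varphi(u)+1$.
* With the plus sign, $u_2-u_1$ is a period of $\varphi$. A real period is impossible for the same reason. A nonreal period would extend $\varphi$ to an entire function with doubly periodic derivative, forcing $\varphi'\equiv1$. This is also a contradiction.

The derivative $\varphi'$ is bounded, so the differential equation continues $\varphi$ across $\partial\Sigma_*$. By maximality, each edge of $\Sigma_*$ contains a point mapped to $\partial\Sigma_0$. By univalence, the image lies on the corresponding edge. By periodicity, such image points are $1/q$-dense in each edge of $\Sigma_0$.

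Let $w_*=w(\varphi)$. In the wide case we claim that
$$w_*\le\max\big(0,\min(Y,w(X))\big)+\delta/2.\tag{15}$$
Assume $w_*>\delta/2$. The function $\varphi-\mathrm{id}$ is $1/q$-periodic, has bounded imaginary part, and vanishes at 0. So it is $O(N^{-\infty})$ in $C^1$ on $\mathbb S_{w_*-\delta/4}$. Thus $\mathbb S_{w_*-\delta/3}\subset\Sigma_0$, and $P=1+O(N^{-\infty})$ there. Since $Z$ has mean zero, $|Z|\le1$ on $\mathbb S_{w_*-\delta/2}$. This proves (15).

**Step 5: the new solution.** On $\Sigma_*$, put $v=\nu\varphi'/T(\varphi)$. Conservation of $\mathcal H$ gives $|v|\le N^{C-B/10}$. Define
$$\tau(u)=\frac{\nu_0}\nu\int_0^u(1+v\rho(\varphi,v))\,du.$$
By (13), $\tau-\mathrm{id}$ is $1/q$-periodic. Since $\operatorname{Im}\varphi$ is bounded, $|\varphi'|\le C/\text{depth}$. Therefore
$$|\tau'-1|\le\min\big(\tfrac12,\ C|\nu|/\text{depth}\big).$$
So $\tau$ is univalent. Integrating along $\mathbb R$ and then vertically gives $|\tau-\mathrm{id}|\le d:=N^6|\nu|\le N^{-B}$.

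Let $\tilde\Sigma$ be $\Sigma_*$ shrunk by $3d$. By Rouché's theorem, $\tau^{-1}$ is defined on $\tilde\Sigma$. Its image lies at depth at least $2d$ and contains all points of depth at least $5d$.

Let $\Theta(\theta,z)$ be the first component of $\Phi(\theta,z/T(\theta))$. On $\Sigma_0\times\{|z|<N^{-C}\}$, the function $\Theta-\theta$ has $C^1$ norm $O(N^Cr)$. Define $\chi$ on $\tilde\Sigma$ by
$$\chi(\tau(u))=\Theta(\varphi(u),\nu\varphi'(u)).$$

*The function $\chi$ is univalent.* Suppose that $u_1,u_2$ give the same value, with $|\varphi'(u_2)|\le|\varphi'(u_1)|$. Then
$$|\varphi(u_1)-\varphi(u_2)|\le|\nu|\,|\varphi'(u_1)-\varphi'(u_2)|\le2|\nu\varphi'(u_1)|.$$
Koebe's quarter theorem gives $|u_1-u_2|<9|\nu|$. By the distortion theorem on the disc of radius $d$ about $u_1$, the left member is at least $\frac12|\varphi'(u_1)||u_1-u_2|$. The middle member is at most $CN^{-6}|\varphi'(u_1)||u_1-u_2|$. So $u_1=u_2$.

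We now check the stated properties.

*Property 1.* In the parameter $\tau$, the map $\mathcal F^1$ acts on the curve $(\varphi,v)$ as translation by $\alpha$, and $\mathcal R$ acts as translation by $p/q$. By (11), $|E(\tilde X)|\le N^Ce^{-N^6}\le(N')^{-B}$. Also $\chi(\tau+\omega)=\chi(\tau)+\omega+O(N^Cr)$, which gives the second inequality.

*Property 2.* We have $|\chi'|\le C(|\varphi'|+|\nu\varphi''|)\le N^C/|\nu|\le N^Crq'$. Now use $m(X)\le N$ and $\log q'\le CN$.

*Property 3.* We have $5d\sup|\varphi'|\le N^{C-B/10}$. So in the wide case, Step 4 shows that every point of $\partial\Sigma$ is within $3\delta$ of $\chi(\tilde\Sigma)$.

Property 4 and the other bounds on strips follow from Step 3 and (15). In the real cases, (14) gives $\chi'\circ\tau\ge\varphi'/4$ on $\mathbb R$, and hence the lower bounds on $\tilde X'$. In (c), assumption (12) gives $Y\ge-\delta$.

**Step 6: a large resonant term.** Suppose (12) fails. Let $\Omega=\Lambda^2\nu_0^2/\bar T\ge q'^{-3}$ be the oscillation of $U$ on $\mathbb R$. Take a maximum point $\theta_0$ of $U$. Choose $v_0$ with the sign of $\alpha$ and with $T(\theta_0)v_0^2=\Omega$.

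Write the true orbit of $\Phi^{-1}G\Phi$ through $(\theta_0,v_0)$ as $(\theta_j+jp/q,v_j)$. It determines a solution $(x_j)$ of (1). By (11), $\mathcal H$ changes by $o(\Omega)$ during $4qq'$ steps. During this time,
$$U(\theta_j)\ge\min U+\Omega/3,\qquad|\theta_{j+1}-\theta_j|\le N^Cr\sqrt\Omega.$$
Since $|U''|\le1$, the points $\theta_j$ stay at distance at least $\sqrt\Omega/2$ from each minimum point of $U$, and they cannot jump over one. So $|\theta_j-\theta_0|\le1/q$, and $|x_{4qq'}-4pq'-x_0|<1$.

Since $4q'|q\omega-p|>2$, the monotone sequence in (5) moves in the direction opposite to the sign of $\alpha$. Consequently, whenever $x_{j+q}-p-x_j$ has the sign of $\alpha$, the interval between $x_j$ and $x_{j+q}-p$ has mass at most $|q\omega-p|<1/q'$.

The vector field of $\mathcal F^t$ has Lipschitz constant $N^Cr\ll1/q$. At $(\theta_0,v_0)$, its second component is negligible compared with its first, because $U'(\theta_0)=0$. So for $0\le j<q$, the displacement over $q$ steps is
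$$qrT(\theta_0)v_0\cdot(1+o(1),\,o(1)).$$
Its size is at least $\Lambda/(3q'\sqrt{K_0})$, and it takes place within $N^Cr$ of $\theta_0+jp/q$. Choosing $j$ with $X'(\theta_0+jp/q)\ge[X'](\theta_0)$, we obtain
$$L_{n+1}(V)\ge c\,\Lambda K_0^{-1/2}\min_{\mathbb R}[X'].$$
Here $[X']\ge1/2$ in the wide case, and $[X']\ge1/N$ in the thin case. In both cases $L_{n+1}(V)\ge c\log q$.

Finally, consider (d). Near $\mathbb R$, the function $Z$ and the function $\tilde X$ of (b) were obtained by a finite sequence of operations determined by $n$ and $N$ alone. These were Fourier projections, integrations, compositions, flows, and locally unique solutions of holomorphic equations. Each preserves reality and holomorphic dependence on parameters. This completes the proof of Propositions 4 and 5. ∎

## 4. Finding an approximate solution

A *good solution at index $n$* is a $q_n$-solution with $|E(X)|\le q_n^{-B}$ and $m(X)\le q_n(\log q_n)^{-100}$. Put
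$$L^{(i)}(V)=\max_{n\le n_i+1}L_n(V).$$

**Lemma 6.** *Let $V$ be admissible, $i$ large, and $b_{n_i}\ge i^{-2}$. Then either $L^{(i+1)}(V)\ge i^2$, or there is a real good solution $(V,X)$ at index $n_{i+1}+1$ with $w(X)\ge Q_{i+1}^{-2}$ and $|X^+-X-\omega|\le3/2$.*

*Proof.* Assume $L^{(i+1)}(V)<i^2$. Let $p,q,q'$ belong to the index $n_i$. Then $|f^q-\mathrm{id}-p|\le2i^2/q'$. Put $N_0=\max(q,\max_{|j|\le q}\operatorname{Lip}f^j)$. Since $\log q'\ge q/i^2$, Lemma 3 gives $N_0=q'^{\,o(1)}$ as $i\to\infty$. Below, $\eta$ denotes quantities that are $O(N_0^C/q')$.

Along every orbit $(f^j\xi_0)_{0\le j\le q}$, a limit of difference quotients gives a solution of the Jacobi equation with values in $[1/N_0,N_0]$. By (8), the inverse of the Dirichlet operator has norm at most $N_0^C$.

We can therefore solve (1), with $x_0=\xi$ and $x_q=\xi+p$, by contraction near this orbit. This works for complex $\xi$ with $|\xi-\xi_0|<N_0^{-C}$. For real $\xi$ the solution is within $\eta$ of $(f^j\xi)$. By uniqueness, the local solutions glue to holomorphic functions $z_j(\xi)$ on a strip of width $N_0^{-C}$, with $z_j(\xi+1)=z_j(\xi)+1$. Comparing difference quotients with step $q'^{-1/2}$ shows that $1/(2N_0)\le z_j'\le2N_0$ on $\mathbb R$.

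Let $g_0=\frac1q\sum_{j<q}z_j$. On $\mathbb R$,
$$g_0\circ f-g_0=(f^q-\mathrm{id})/q+\eta=\omega+\eta.$$
The inverse $X=g_0^{-1}$ extends to a strip of width $N_0^{-C}$ on which $|\arg X'|\le1/10$ and $|X'|^{\pm1}\le4N_0$. In particular, it is univalent there. On $\mathbb R$ we have $X^\pm=f^{\pm1}\circ X+\eta$, so $E(X)=\eta$ by (2). The three-lines theorem gives $|E(X)|\le q'^{-1/3}$ on the strip of half the width.

Let $N$ be a sufficiently large fixed power of $N_0$, and restrict $X$ to $\mathbb S_{N^{-1/2}}$. Then $|X^+-X-\omega|\le5/4$, and the hypotheses of Proposition 5 hold. Its first alternative is excluded, because $c\log q>i^2$. We obtain a real wide solution at index $n_i+1$, of width at least $2q'^{-1/10}$.

Now apply Proposition 4(b) or (c) at each of the indices $n_i+1,\dots,n_{i+1}$. The first alternative in (c) is again excluded. The hypotheses persist for the following reasons.

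* The bounds on $X'$ persist because $N'/N\ge1+1/N$.
* A resonant step at index $n$ leaves width at least $q_n^{-2}\ge2q_{n+1}^{-1/10}$.
* A run of nonresonant steps starting at index $n$ loses width at most $Cq_n^{-4/5}$.
* Both kinds of step preserve the inequalities $q_n\le N\le\exp(q_n^{1/10})$.

The last step is resonant by (3). It yields the required good solution. ∎

## 5. Accumulating the resonances

The next lemma turns the height reached by a univalent function into a lower bound for a prescribed Fourier coefficient.

**Lemma 7.** *Let $(V,X)$ be a good solution at a large index $n$. Put $q=q_n$ and $\delta=(\log q)^2/q$. Suppose that $t\ge(\log q)^{-3}$, that $|\operatorname{Im}X|\le t/2$ on $\mathbb R$, and that $h:=h_X(t)\le w(X)-\delta$. Then there are $1\le k\le q^2$, a function $\mathrm{cs}\in\{\cos,\sin\}$ and a sign such that*
$$\Big|\int_0^1\mathrm{cs}(2\pi kX(\theta))\,e^{\pm2\pi iq\theta}\,d\theta\Big|\ge q^{-4}e^{2\pi kt-2\pi qh}.$$

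*Proof.* Up to exchanging the two half-planes, there is $\theta_0$ with $\operatorname{Im}\theta_0=h$ and $\operatorname{Im}X(\theta_0)=t$. Consider
$$F(\theta)=\big(1-e^{2\pi i(X(\theta_0)-X(\theta))}\big)^{-1}.$$
By univalence, its only pole mod 1 is $\theta_0$. By Koebe's theorems, $|F|\le q^C$ on the line $\operatorname{Im}\theta=h+\delta/2$. The residue theorem gives
$$\int_0^1Fe^{2\pi iq\theta}d\theta=\frac{e^{2\pi iq\theta_0}}{X'(\theta_0)}+O\big(q^Ce^{-2\pi qh-\pi q\delta}\big).$$
The first term has modulus at least $e^{-2\pi qh}/q$, and the second is negligible in comparison.

On $\mathbb R$, expand $F$ as a geometric series. The term $k=0$ integrates to zero. The terms $k>q^2$ contribute $O(t^{-1}e^{-\pi q^2t})$, which is also negligible. One of the remaining $q^2$ terms gives the claim. ∎

### Families

A *family at index $n$* consists of good solutions $(V_\zeta,X_\zeta)$ at index $n$, for $|\operatorname{Im}\zeta|\le1$, with two properties.

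* The potential $V_\zeta$, and the restriction of $X_\zeta$ to a common strip, depend continuously on $\zeta$, and holomorphically in the interior. The full strip of $X_\zeta$ may vary with $\zeta$.
* For real $\zeta$, the pair is real and $V_\zeta$ is admissible.

Given numbers $s>0$, $0<y\le\psi$ and $0<\Delta\le1/2$, put
$$s_\tau=(1-\tau)\sigma+\tau s,\qquad y_\tau=(1-\tau)\psi+\tau y,\qquad H(\tau)=\inf_{|\operatorname{Im}\zeta|\le\tau}h_{X_\zeta}(s_\tau).$$
The family has *type* $(s,y,\psi,\Delta)$ if
$$H(1)\ge y,\qquad H(1-\Delta)\le y_{1-\Delta},\qquad\ell_\pm(X_\zeta)\ge s+2\sigma\Delta\ \text{ for all }\zeta.\tag{16}$$
The first inequality forces $s\ge y$.

A family at index $n_l+1$ is *fresh* if, in addition, $y,\Delta\ge Q_l^{-2}/(6\sigma)$ and $\ell_\pm(X_\zeta)\ge s+3\sigma\Delta$.

In §6 we start at a large index $n_{l_0}+1$ from a constant fresh family given by Lemma 6, with $\psi\le C$. We then apply Lemmas 8 and 9 alternately. The two lemmas concern the families that arise in this process. The following bounds hold throughout it, and we will not repeat their verification.

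* The step at index $n$ increases $\sup|X^+-X-\omega|$, $\sup_{\mathbb R}|\arg X'|$ and $\sup_{\mathbb R}|\operatorname{Im}X|$ by at most $q_n^{-10}$. The required bounds on $|X'|$ follow from Proposition 4 with $N=q_n$.
* The levels $\ell_\pm$ never increase. The potential added at index $n$ is $O(q_n^{-B})$ on the strip where $|V|\le1$ is required.
* The number $s$ decreases in total by $O(Q_{l_0}^{-9})$, so it stays above $Q_{l_0}^{-2}/(12\sigma)$. Hence $|\operatorname{Im}X_\zeta|\le s/2$ on $\mathbb R$.
* The increases of $\psi$ are summable, so $\psi\le C$.

**Lemma 8.** *A fresh family at index $n_l+1$, of type $(s,y,\psi,\Delta)$, yields a family at index $n_{l+1}$ with the same potentials. Its type is $(s,y',\psi',\Delta)$, where $y'\ge y/2$ and $\psi'\le\psi+1/Q_l$.*

*Proof.* Apply Proposition 4(b), with $N=q_n$, at each intervening index. These indices are noncritical. By (3), the sum of $\beta+4\delta$ over them is at most
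$$\eta:=C(\log q_{n_l+1})^{-4}\le CQ_l^{-3.6}.$$
By (a) and (10), each step changes $h_{X_\zeta}(t)$, for $t\ge s$, by at most $\beta+4\delta$. Since $\eta\ll y$, all solutions remain wide and have $Y\ge4\delta$.

The levels $\ell_\pm$ lose at most $\sum3(\log q_n)^{-98}\le\sigma\Delta$. So (16) holds with $y'=y-\eta$ and $\psi'=\psi+2\eta/\Delta$. ∎

By (3), the resulting family has $y',\Delta\ge(\log Q_{l+1})^{-3}$.

**Lemma 9.** *Consider a family of type $(s,y,\psi,\Delta)$ at a critical index $n$. Put $q=q_n$, and assume $y,\Delta\ge(\log q)^{-3}$. After changing the potentials, by at most $1/q$ in norm for real $\zeta$, and reparametrizing, one of the following holds.*

* *$L_{n+1}(V_\zeta)\ge c\log q$ for some real $\zeta$.*
* *There is a fresh family at index $n+1$ with $\psi'\le\psi-b_n/\pi+q^{-1/2}$.*

Here we assume that $\|V_\zeta\|\le\varepsilon-1/q$ for real $\zeta$, as will be the case in §6.

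*Proof.* Put $\lambda=\log q$. The step is resonant, with $N=q$, $\delta=\lambda^2/q$ and $\beta\ge\lambda^{-5}/\pi$.

*Step 1: decreasing $\Delta$.* Divide $[1-\Delta,1]$ into equal intervals of length between $\lambda^{-10}$ and $2\lambda^{-10}$. By (16), one of them, say $[\tau_0,\tau_1]$, satisfies $H(\tau_0)\le y_{\tau_0}$ and $H(\tau_1)\ge y_{\tau_1}$.

Replace $\zeta$ by $\tau_1\zeta$. The resulting family has type $(s_{\tau_1},y_{\tau_1},\psi,1-\tau_0/\tau_1)$. So we may assume $\lambda^{-10}\le\Delta\le4\lambda^{-10}$, with the same $\psi$ and with $y\ge\lambda^{-3}$.

*Step 2: the perturbation.* Put $t=s_{1-\Delta}$ and $H_0=H(1-\Delta)$. Choose $\zeta_1$ with $|\operatorname{Im}\zeta_1|\le1-\Delta$ and $h_{X_{\zeta_1}}(t)\le H_0+1/q$. Since $\ell_\pm-t\ge\sigma\Delta$ and $m(X_{\zeta_1})\le q\lambda^{-100}$, we have $h_{X_{\zeta_1}}(t)\le w(X_{\zeta_1})-\delta$. So Lemma 7 applies.

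The integral in that lemma is a bounded holomorphic function of $\zeta$. By the maximum principle, there is $\zeta_2$ with $|\operatorname{Im}\zeta_2|=1-\Delta$ at which its modulus is at least $cq^{-4}e^{2\pi kt-2\pi qH_0}$. Define
$$W_\zeta(x)=q^{-B-3}e^{-2\pi k\sigma}\cos\big(2\pi k(\sigma-s)(\zeta-\operatorname{Re}\zeta_2)\big)\,\mathrm{cs}(2\pi kx).$$
With $\tau=|\operatorname{Im}\zeta|$, we have
$$|W_\zeta(x)|\le q^{-B-3}e^{2\pi k(|\operatorname{Im}x|-s_\tau)}.$$
In particular, $W_\zeta$ is real and $\|W_\zeta\|\le1/q$ for real $\zeta$.

Cut each side of the strip of $X_\zeta$ at the height where $\pm\operatorname{Im}X_\zeta$ first reaches $s_\tau$, if it does. The new strip has $w=h_{X_\zeta}(s_\tau)\ge y$ and $\ell_\pm\ge s$. At $\zeta_2$ it has $w\ge H_0$. On this strip, both $(V_\zeta,X_\zeta)$ and $(V_\zeta+W_\zeta,X_\zeta)$ are wide $q$-solutions.

Adding $W_\zeta$ changes $e$ by $W_\zeta\circ X_\zeta$, up to a constant. So for one of these two families, and some $k_0\in\{q,-q\}$,
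$$|\hat e_{\zeta_2}(k_0)|\ge cq^{-B-7}e^{-2\pi qH_0}.$$
Keep that family. For large $B$, this lower bound dominates the error in Proposition 4(a). Therefore
$$|\hat Z_{\zeta_2}(k_0)|\ge q'^2q^{-B-C}e^{-2\pi qH_0}.\tag{17}$$

*Step 3: concavity.* By the three-lines theorem, the functions
$$Y_j(\tau)=-\frac1{2\pi|j|}\log\sup_{|\operatorname{Im}\zeta|\le\tau}|\hat Z_\zeta(j)|$$
are concave and nonincreasing on $[0,1]$. So is their infimum $Y(\tau)=\inf_{|\operatorname{Im}\zeta|\le\tau}Y_\zeta$, where $Y_\zeta$ is the number in Proposition 4.

By (a), $Y_j(1)\ge y-\beta-\delta$ for every $j$. By (16) and (17), $Y_{k_0}(1-\Delta)\le y_{1-\Delta}-\beta+\delta$. Concavity of $Y_{k_0}$ extends this upper bound to smaller $\tau$. With $\kappa=\psi-y$, we obtain
$$Y(1)\ge y-\beta-\delta,\qquad Y(\tau)\le y+\kappa(1-\tau)-\beta+2\delta/\Delta\quad(0\le\tau\le1-\Delta).\tag{18}$$

Put $s'=s-4\sigma\Delta$ and $\gamma=10\sigma\Delta$. Note that $\gamma+\kappa\Delta\ll\beta$. The function $M_{X_\zeta}$ is convex, with $M_{X_\zeta}(0+)\le s/2$ and $M_{X_\zeta}(y)\le s$. Since $y\le s$, it follows that
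$$h_{X_\zeta}(s')\ge y-8\sigma\Delta\ge y-\gamma+\delta.\tag{19}$$
By property 3, every $\tilde X_\zeta$ given by Proposition 4 has $\ell_\pm\ge s-3\lambda^{-98}\ge s'+3\sigma\Delta$. The new type will be $(s',y',\psi',\Delta)$.

*Case 1: $Y(0)>y-\gamma$.* By (18), there is $\tau'\in(0,1-\Delta)$ with $Y(\tau')=y-\gamma$, and
$$\kappa(1-\tau')\ge\beta-\gamma-2\delta/\Delta.$$
Put $\kappa'=(\beta-\gamma+\delta)/(1-\tau')$. Then $\kappa'\le\kappa+C\delta/(\beta\Delta)$. Concavity and the lower bound on $Y(1)$ give
$$Y(\tau)\le y-\gamma+\kappa'(\tau'-\tau)\qquad(\tau\le\tau').$$

Proposition 4(b) applies for $|\operatorname{Im}\zeta|\le\tau'$. Take the family $(V_{\tau'\zeta},\tilde X_{\tau'\zeta})$, with
$$y'=y-\gamma-3\delta,\qquad\psi'=y'+\kappa'\tau'+4\delta/\Delta.$$
The first inequality in (16) follows from (10) and (19). The second follows from $w(\tilde X_\zeta)\le Y_\zeta+\delta$ and the bound on $Y(\tau'(1-\Delta))$. Finally, $\kappa'\tau'=\kappa'-(\beta-\gamma+\delta)$, so
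$$\psi'\le\psi-\beta+C\delta/(\beta\Delta)\le\psi-\beta+q^{-1/2}.$$

*Case 2: $Y(0)\le y-\gamma$.* Choose a real $\zeta$ with $Y_\zeta\le Y(0)+\delta$, and apply Proposition 4(b) or (c) to it. Either $L_{n+1}(V_\zeta)\ge c\log q$, or we obtain a real $\tilde X$.

In the latter case, put $y'=h_{\tilde X}(s')$. In (b), the bounds (10) and (19) give $y'\ge Y_\zeta-3\delta$. In (c), they are replaced by the inclusion $\chi(\mathbb S_{q^{-2}})\subset\mathbb S_{1/q}$, which gives $y'\ge q^{-2}$. In both cases,
$$y'\ge q^{-2},\qquad w(\tilde X)\le y'+5\delta,\qquad y'\le Y(0)+7\delta.$$
So the constant family $(V_\zeta,\tilde X)$ is fresh, with $\psi'=y'+5\delta/\Delta$. By (18) at $\tau=0$, we have $\psi'\le\psi-\beta+q^{-1/2}$. ∎

## 6. Proof of the theorem

Put $\varepsilon_i=\varepsilon-\sum_{l>i}1/Q_l$. This is positive for large $i$.

**Proposition 10.** *Let $i$ be large. Let $V$ be admissible with $\|V\|\le\varepsilon_i$, and put $L=L^{(i)}(V)$. There are $j>i$ and an admissible $V^*$ such that*
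$$\|V^*\|\le\varepsilon_j,\qquad L^{(j)}(V^*)\ge j^2/2,\qquad\sum_{l=i+4}^{j+3}b_{n_l}\le\frac CL+C\sum_{l=i+4}^{j+3}l^{-2}.$$

*Proof.* Write $L=L_n(V)$ with $n\le n_i+1$. Then $q_{n+2}\le Q_{i+3}$. By Lemma 2 and (3),
$$b_{n_l}\le C/L+l^{-2}\qquad\text{for every }l\ge i+4.\tag{20}$$

Let $k\ge i+4$ be the first index with $b_{n_k}\ge k^{-2}$. It exists because $\sum b_{n_l}=\infty$. Apply Lemma 6 at $k$. If its first alternative holds, take $j=k+1$ and $V^*=V$. The terms with $l<k$ are at most $l^{-2}$, and (20) bounds the remaining five.

Otherwise we have a real good solution $(V,X)$ at index $n_{k+1}+1$. Define a periodic potential $\tilde V$ by
$$\tilde V'\circ X=V'\circ X-E(X).$$
This is possible because $X'E(X)$ has mean zero. The map $x\mapsto X(X^{-1}x+\omega)$ is an exact circle for $\tilde V$. By (3), $|E(X)|\le\exp(-Q_{k+1}^{0.9})\le e^{-C_0q_{n+2}}$. Lemma 1 therefore gives
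$$\max_{\mathbb R}X'\ge L_n(\tilde V)\ge c_0L.$$
Thus the convex function $M_X$, which vanishes at 0, has slope at least $c_0L$. Put
$$y=\tfrac12Q_{k+1}^{-2},\qquad s=M_X(y),\qquad\Delta=\frac y{3\sigma},\qquad\psi=y+\frac\sigma{c_0L}.$$
Then $h_X(s_{1-\Delta})\le y+\sigma\Delta/(c_0L)=y_{1-\Delta}$, and $\ell_\pm(X)\ge2s\ge s+3\sigma\Delta$. So the constant family $(V,X)$ is fresh, of type $(s,y,\psi,\Delta)$.

Apply Lemmas 8 and 9 alternately. At each critical index $n_l$ that is passed, $\psi$ decreases by at least $b_{n_l}/\pi-l^{-2}$. Since $\psi$ stays positive and $\sum b_{n_l}=\infty$, the process must stop. So the first alternative of Lemma 9 occurs at some index $n_j$ with $j\ge k+2$.

This gives a real potential $V^*$ with $\|V^*\|\le\varepsilon_j$ and $L^{(j)}(V^*)\ge c\log Q_j\ge j^2$. Positivity of the last value of $\psi$ gives
$$\sum_{l=k+2}^{j-1}b_{n_l}\le\frac CL+C\sum_{l=k+1}^{j-1}l^{-2}.$$
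The terms with $l<k$ are at most $l^{-2}$. The six terms $l=k,k+1,j,j+1,j+2,j+3$ are bounded by (20). ∎

Start with $V_0=0$ and a large $i_0$, and iterate Proposition 10. We obtain indices $i_0<i_1<\cdots$ and admissible potentials $V_m$ with $L^{(i_m)}(V_m)\ge i_m^2/2$ for $m\ge1$. The intervals $[i_m+4,\,i_{m+1}+3]$ partition the integers $l\ge i_0+4$. Therefore
$$\sum_{l\ge i_0+4}b_{n_l}\le C+C\sum_{m\ge1}i_m^{-2}+C\sum_ll^{-2}<\infty.$$
This contradicts $\sum b_{n_l}=\infty$, and the theorem is proved. ∎
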